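\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\duk}{\noindent{\bf Proof. }}
\newcommand{\kduk}{\hfill$\Box$\bigskip}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\gex}{\mathrm{gex}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\w}[1]{\mathtt{#1}}

\newtheorem{veta}{Theorem}[section]
\newtheorem{lema}[veta]{Lemma}
\newtheorem{dusl}[veta]{Corollary}
\newtheorem{defi}[veta]{Definition}
\newtheorem{prob}[veta]{Problem}

\begin{document}

\title{Extremal problems for ordered (hyper)graphs: linearity is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a finite family of forbidden 0-1
matrices has a linear extremal function, even if all the matrices are acyclic.
The same holds for ordered graphs and for Klazar's ordered hypergraphs. For
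families of connected matrices, on the other hand, we characterize linearity by
a finite criterion. The extremal function of such a family is either $O(n)$ or
at least $n$ times a fixed iterate of the logarithm. Both results rest on a
Ramsey theorem that extracts from matrices with superlinearly many entries a
rule for ordering trees, and on a construction that realizes every such rule
locally.
\end{abstract}

\section{Introduction and motivation}

Suppose that we are given a finite list $\F$ of forbidden graphs and have to
decide whether the $n$-vertex graphs avoiding all of them have $O(n)$ edges.
For unordered graphs one glance at the list suffices: the answer is yes exactly
if it includes a forest. Indeed, a graph of large average degree contains every
small forest, and there are graphs of large average degree and large girth.

Let us now order the vertices. By a {\em matrix\/} we mean a finite bipartite
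graph whose two sides, the {\em rows\/} and the {\em columns\/}, are linearly
ordered; its edges are the 1s of a 0-1 matrix. A matrix {\em contains\/} another
one if there are increasing injections of rows and of columns that send edges
to edges. Forbidden matrices have no isolated vertices. We write $\ex(\F,n)$
for the maximum number of edges in a matrix that has at most $n$ vertices and
contains no member of $\F$. Up to a constant factor this is the usual extremal
function of $n\times n$ matrices. As usual, $f\ll g$ means $f=O(g)$, and
$\alpha(n)$ is the inverse Ackermann function. The acyclic matrices
$$
\begin{pmatrix}1&0&1\\1&1&0\end{pmatrix}\quad\mbox{and}\quad
\begin{pmatrix}1&0&1&0\\0&1&0&1\end{pmatrix}
$$
have extremal functions of order $n\log n$ and $n\alpha(n)$, respectively
(F\"uredi \cite{fure}, Bienstock and Gy\H ori \cite{bien}, F\"uredi and Hajnal
\cite{fuha}). So the unordered criterion fails. F\"uredi and Hajnal asked which
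matrices have linear extremal functions. Klazar \cite{klaz} extended the theory
to ordered hypergraphs. He ended by asking for information on the forests whose
extremal function is $\ll n$, and on those for which it is
$\ll n\cdot f(\alpha(n))$ with a primitive recursive $f$.

Much has been learned since. Marcus and Tardos \cite{mata} proved that
permutation matrices are linear. Keszegh \cite{kesz} and Geneson \cite{gene}
showed that there are infinitely many minimal nonlinear matrices. Geneson and
Pettie \cite{gepe} exhibited an explicit infinite set of them and determined the
linear matrices with five 1s. Every acyclic matrix has extremal function
$n^{1+o(1)}$ (Gishboliner and Li \cite{gili}), although not always
$n(\log n)^{O(1)}$ (Pettie and Tardos \cite{peta}). F\"uredi, Kostochka, Mubayi
and Verstra\"ete \cite{fkmv} characterized the linear ordered {\em trees\/} and
showed that all other trees give $\gg n\log n$; see Kucheriya and Tardos
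\cite{kuta} for an edge-ordered analogue. Families behave differently from
their members. Tardos \cite{tard05} found a pair of matrices with extremal
function of order $n\log\log n$, and in \cite{tard13} he constructed geometric
graphs with no short self-intersecting path and with $n$ times an iterated
logarithm edges. To our knowledge no general criterion was known for families,
not even for families of trees.

In this article we settle the decision problem for finite families. Our main
result, Theorem~\ref{main}, is that {\em no algorithm decides whether
$\ex(\F,n)\ll n$}. More precisely, from a two-counter machine $M$ we compute a
finite family $\F_M$ of acyclic matrices. If $M$ halts then
$\ex(\F_M,n)\ll n$. If it does not, then
$\ex(\F_M,n)\not\ll n\cdot f(\alpha(n))$ for every primitive recursive $f$.
Corollary~\ref{hyper} transfers this to ordered graphs and hypergraphs, so the
family versions of both of Klazar's classes are undecidable.
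Theorem~\ref{conn} shows that disconnected patterns are to blame. For families
of connected matrices with at most $k$ vertices, linearity is decidable, and a
nonlinear family has
$$
\ex(\F,n)\gg n\cdot\log^{(2^{k+1})}n,
$$
where $\log^{(h)}$ is the $h$ times iterated logarithm. The question of
F\"uredi and Hajnal for a single matrix is not decided by our results.

The proofs use {\em rules\/}, which compare two vertices of a tree according to
the turns made by the path between them. Dicks and \v Suni\'c \cite{disu} used
one such rule to order free products. Theorem~\ref{ramsey} shows that every
nonlinear family is avoided by a rule; its proof adapts the extraction of
indiscernibles from model theory. Theorem~\ref{real} realizes any rule, up to
any prescribed distance, in matrices of large average degree. In
Section~\ref{lex} we study rules that compare by the most significant vertex,
in the manner of the stepping-up lemma \cite{ehr} and of the constructions in
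\cite{fuha,tard13}, and we store an arbitrary set of integers in one of them. A
forbidden pattern has bounded size and cannot check that its components are
joined by a long path. In Section~\ref{undec} we overcome this by making the
row order and the column order together certify such a path.

\section{Definitions and a Ramsey theorem for trees}

We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$ and call
$e(G)/v(G)$ its {\em density\/}. All walks are non-backtracking.

\begin{defi}
A {\em turn graph\/} is a bipartite graph, with sides called rows and columns,
in which the neighbours of each vertex carry a linear order, the {\em local
order\/}. An interior vertex $v_i$ of a walk $v_0v_1\dots v_m$ gets a
{\em letter\/}. A row gets $\w a$ if $v_{i-1}<v_{i+1}$ in its local order, and
$\w A$ otherwise. A column gets $\w b$ if $v_{i-1}<v_{i+1}$, and $\w B$
otherwise. These $m-1$ letters form the {\em word\/} of the walk.
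\end{defi}

Every matrix is a turn graph. In all words, row letters alternate with column
letters. Reversing a walk reverses its word and changes the case of each letter.

\begin{defi}
A {\em rule of range\/} $r\le\infty$ declares some words of odd length less than
$r$ to be positive, subject to the following condition. In every finite turn
tree of diameter at most $r$, the relation ``the path from $u$ to $v$ has a
positive word'' is a strict linear order on the rows and on the columns. The
rule is {\em proper\/} if $\w a$ and $\w b$ are positive. It {\em avoids\/} $\F$
if none of the matrices obtained from trees in this way contains a member of
$\F$.
\end{defi}

\begin{veta}\label{ramsey}
If $\ex(\F,n)\not\ll n$, then some proper rule of infinite range avoids $\F$.
\end{veta}
\duk
Take $\F$-free matrices $G_1,G_2,\dots$ with densities tending to infinity, and
let $V$ be the disjoint union of their vertex sets. For every finite turn tree
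$S$ with at least one edge we construct an ultrafilter $p_S$ on the set of maps
$S\to V$, with two properties.
\begin{enumerate}
\item[(i)] If $S'$ is embedded in $S$, with sides and local orders preserved,
then restriction of maps takes $p_S$ to $p_{S'}$.
\item[(ii)] If $S$ is a star, then $p_S$-almost all maps preserve edges and
sides and are strictly increasing on the neighbours of the centre.
\end{enumerate}
Call a set of edges of $\bigcup G_n$ {\em thin\/} if its degrees are bounded on
all rows or on all columns. Finitely many thin sets cover only $O(v(G_n))$ edges
of $G_n$. So there is an ultrafilter $p$ on the edges that contains no thin set.
This is $p_S$ for a single edge.

Suppose that the trees of diameter at most $d$ have been treated. The centre of
a tree of diameter $d+1$ is a row, a column, or an edge. Fix the kind of centre,
and let $\Omega$ be the following infinite turn tree of diameter $d+1$ with such
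a centre. The children of a central vertex form one increasing sequence indexed
by $\N$. The children of any other non-outermost vertex form two such sequences,
one below and one above its parent. The ends of a central edge count as parents
of each other.

We claim that there is an ultrafilter $q$ on the maps $\Omega\to V$ that
restricts to $p_S$ on every finite subtree $S$ of diameter at most $d$, and
that for $d=1$ satisfies (ii) on finite substars. It suffices to meet finitely
many requirements on a finite subtree $\Omega'$ of diameter $d+1$. For $d=1$
this is possible because every set in $p$ contains arbitrarily large stars
centred on either side. For $d\ge2$, let $S_0$ be $\Omega'$ without its
outermost vertices. Let $S_i$ be $S_0$ together with the outermost vertices of
the $i$-th branch at the centre. Each $S_i$ has diameter at most $d$, and every
subtree of diameter at most $d$ lies in some $S_i$. Given sets
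$X_i\in p_{S_i}$, their restrictions to $S_0$ belong to $p_{S_0}$ and thus have a
common element. We extend it to a member of $X_i$ for each $i$ separately. This
proves the claim.

Now let $S$ have diameter $d+1$ and a centre of the fixed kind. List its
non-central vertices $u_1,\dots,u_m$ in depth-first preorder, visiting children
in their local order, and the row side of a central edge first. Indices
$i_1<\dots<i_m$ determine an embedding of $S$ in $\Omega$: it sends $u_j$ to the
$i_j$-th child, in the appropriate sequence, of the image of its parent. Let
$q_{i_1\dots i_m}$ be the corresponding restriction of $q$, and put
$$
p_S=\lim_{i_1}\ \lim_{i_2}\ \cdots\ \lim_{i_m}\ q_{i_1\dots i_m},
$$
all limits being taken along one non-principal ultrafilter on $\N$. If
$S'\subset S$ has smaller diameter, every $q_{i_1\dots i_m}$ restricts to
$p_{S'}$. If it has the same diameter, then it has the same centre and its list
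is a sublist of that of $S$, so the additional limits have no effect. Hence (i)
holds, and (ii) is inherited from $q$.

Let $u\ne v$ lie on the same side of $S$. One of $f(u)<f(v)$, $f(u)=f(v)$ and
$f(u)>f(v)$ holds for almost all $f$, and by (i) the outcome depends only on the
word of the path from $u$ to $v$. It is not equality. Otherwise we could add a
leaf $v'$ next to $v$, so that the path from $u$ to $v'$ has the same word, and
obtain $f(v)=f(u)=f(v')$, contrary to (ii). So we have a proper rule. Almost
every $f$ embeds the matrix that it makes of $S$ in some $G_n$, and therefore the
rule avoids $\F$.
\kduk

\section{Realizing rules by matrices}

A {\em lift\/} of a turn graph $K$ is a finite bipartite graph $K'$ with a map to
$K$ that preserves sides and edges and is injective on every neighbourhood. It
inherits the local orders, and its walks project to walks with the same words.

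\begin{lema}\label{demands}
Let every vertex $v$ of a finite turn graph $K$ carry a finite nonempty linearly
ordered set $X_v$. Let every edge $uv$ carry at most $h$ {\em demands\/} $x<y$,
where one of $x,y$ is in $X_u$ and the other in $X_v$. Suppose that for each edge
some linear order of the disjoint union $X_u\sqcup X_v$ extends both orders and
meets its demands. Let $m\ge2$.

Then $K$ has a lift $K'$, of density at least $(1-1/m)^h$ times that of $K$,
with increasing maps $\pi_{v'}:X_v\to\Z$ for the vertices $v'$ above each $v$,
which meet the demands on every edge of $K'$. The number $v(K')$ is at most the
result of $h$ iterations of $N\mapsto mN3^N$ applied to $\sum_v|X_v|$.
\end{lema}
\duk
We use induction on $h$, bounding the total number of elements carried by the
vertices of the lift. For $h=0$ take $K'=K$. Otherwise fix the linear order on
each edge, and on each edge that has demands remove one whose lower element is
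smallest. Let $K'$ and $\pi$ solve the remaining problem. We may assume that all
values of $\pi$ lie in $[1,N]$, where $N$ is the number of elements carried by
$K'$.

The new lift has the vertices $(v',t)$ with $1\le t\le m3^N$, and we place
$x\in X_v$ at the position $t+3^{\pi_{v'}(x)}$. Consider an edge $u'v'$ with
removed demand $x<y$, where $x\in X_u$, and put $\Delta=3^{\pi_{u'}(x)}$. On an
edge without demands put $\Delta=0$. Join $(u',t)$ to $(v',t+\Delta)$ whenever
both exist. At most a $1/m$ fraction of the edges is lost.

The removed demand is now met. So is every other demand with lower element in
$X_u$, because $\Delta\ge0$. Consider a demand $y_1<x_1$ with $y_1\in X_v$. In
the fixed order $x<y_1<x_1$. Hence both $\pi_{u'}(x)$ and $\pi_{v'}(y_1)$ are less
than $\pi_{u'}(x_1)$, and $\Delta+3^{\pi_{v'}(y_1)}<3^{\pi_{u'}(x_1)}$, as required.
\kduk

\begin{veta}\label{real}
Let $K$ be a finite turn graph, let $\ell\ge2$, and fix a rule of range $2\ell$.
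Then $K$ has a lift $K'$, of at least half its density, with linear orders on
the rows and on the columns, such that the ends of every walk of even length
between $2$ and $\ell$ are distinct and compare as the rule prescribes. In
particular, $K'$ has girth greater than $\ell$.

The number $v(K')$ is bounded by a primitive recursive function of $\ell$ and
$v(K)$. For fixed $\ell$ it is at most $\exp^{(h)}(O(v(K)^2))$, where
$h=2^{\ell+1}-2$.
\end{veta}
\duk
The walks of length at most $\ell$ from a vertex $v$ form a rooted turn tree
$T_v$. We order it by the rule, with rows before columns. Fix a directed edge
$uv$ and a word $\omega$ of length less than $\ell$, possibly empty. The walks
with word $\omega$ that end with $uv$ define, when reversed, vertices of both
$T_u$ and $T_v$, and the two trees order these vertices alike. If there are any,
call the largest the {\em token\/} $z(uv,\omega)$.

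Let $X_v\subset T_v$ consist of the root and the tokens of all directed edges
entering or leaving $v$. For each token $z(uv,\omega)$ we demand that its copy
in $X_u$ be below its copy in $X_v$. An edge then has at most $h$ demands. Its
tokens are distinct and are ordered alike in $X_u$ and $X_v$. So we can merge the
two orders with the two copies of each token consecutive, in the demanded order.
Apply Lemma~\ref{demands} with $m=2h$, and order the vertices of $K'$ by the
positions of their roots, breaking ties arbitrarily.

Take a walk of length $j\le\ell$ in $K'$ with a positive word, and let
$v_0\dots v_j$ be its projection. Let $\omega_i$ be the word of $v_0\dots v_i$ and
$z_i=z(v_{i-1}v_i,\omega_i)$. Then $z_1$ is the root of $X_{v_0}$. In $X_{v_i}$ we
have $z_i\le z_{i+1}$, because the walk defining $z_i$, extended to $v_{i+1}$, has
the word $\omega_{i+1}$. In $X_{v_j}$ the token $z_j$ is below the root, because
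$\omega_j$ is positive. Together with the demands, these inequalities place the
first vertex of the walk strictly below the last. The other walks of even length
are reversals of these.
\kduk

\begin{veta}\label{conn}
Let $\F$ be a family of connected matrices with at most $k$ vertices each. The
following statements are equivalent, and it is decidable whether they hold.
\begin{enumerate}
\item $\ex(\F,n)\not\ll n$.
\item Some proper rule of range $2k$ avoids $\F$.
\item $\ex(\F,n)\gg n\cdot\log^{(2^{k+1})}n$.
\end{enumerate}
\end{veta}
\duk
Clearly 3 implies 1, and 1 implies 2 by Theorem~\ref{ramsey}. Assume 2 and apply
Theorem~\ref{real} to $K_{d,d}$ with $\ell=k$. In the resulting matrix every
connected subgraph with at most $k$ vertices is a tree ordered by the rule. So
the matrix is $\F$-free, and so is any union of disjoint copies of it. Its
density is at least $d/4$, and it has at most $\exp^{(h)}(O(d^2))$ vertices, with
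$h=2^{k+1}-2$. Thus $\ex(\F,n)\gg n(\log^{(h)}n)^{1/2}$, which gives 3.

Statement 2 is a finite problem. There are finitely many sets of words to try.
The axioms of a linear order need be checked only on trees spanned by at most
three vertices, and avoidance only on trees with at most $k$ vertices.
\kduk

\section{Lexicographic rules}\label{lex}

To every infinite word $s$ we assign an order $<_s$ in each turn tree. It orders
the columns if $s$ begins with a row letter, and the rows otherwise. Write
$s=cs'$, where $c$ is a letter. The {\em pivot\/} of two vertices $u\ne v$ is the
$<_{s'}$-largest vertex of the opposite side on the path between them. We put
$$
u<_sv\iff\mbox{on the path from $u$ to $v$ the pivot has the letter $c$.}
$$
This is a recursion on the distance of $u$ and $v$, and the outcome depends only
on the word of the path. Transitivity follows by induction on the diameter. In
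the tree spanned by three vertices, let $z$ be the $<_{s'}$-largest vertex of the
opposite side. The three vertices occupy at least two branches at $z$. Those in
different branches compare as the branches do in the local order at $z$, or in
its reverse, so there is no directed triangle. Hence one such order for the rows
and one for the columns form a rule of infinite range. We write, for instance,
$\w{aB}\dots$ for an arbitrary infinite word beginning with $\w{aB}$.

A word, or a walk, is {\em valid\/} if neither $\w{Ab}$ nor $\w{bA}$ occurs in it
as a factor. Exchanging rows with columns and reversing all local orders swaps
$\w a$ with $\w B$ and $\w A$ with $\w b$; this symmetry preserves validity. A
vertex of a path {\em follows\/} $c$ if the preceding vertex has the letter $c$.
It is an {\em $s$-record\/} if it is $<_s$-larger than all earlier vertices of its
side. We often use that, in an order $\w b\dots$, a row following $\w B$ is
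smaller than the preceding row, and the analogous facts for the other letters.

\begin{lema}\label{records}
Let $s$ be one of $\w{aB}\dots$, $\w{Ba}\dots$, $\w{baB}\dots$, $\w{ABa}\dots$. On a
valid path, every vertex that follows the first letter of $s$ is an $s$-record.
\end{lema}
\duk
Let $s=\w{aB}\dots$ and let the column $v$ follow $\w a$. Let $u$ be the last
earlier column that follows $\w a$, or the first column if there is none. By
induction $u$ is a record. The columns strictly between $u$ and $v$ follow
$\w A$ and so have the letter $\w B$. Thus the rows between $u$ and $v$ increase
in the order $\w B\dots$. The last of them, which has the letter $\w a$, is the
pivot of $v$ and any column from $u$ on. So $v$ is a record.

Let $s=\w{baB}\dots$. A column with the letter $\w b$ is the first column or
follows $\w a$, so it is an $\w{aB}\dots$-record. It is therefore the pivot of the
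next row and any earlier row. The other two cases are symmetric.
\kduk

\begin{lema}\label{quadrant}
Let $\gamma=\w{AbaB}\dots$ and $\delta=\w{bABa}\dots$. Consider a path that starts
with a row $x$ and a column $w$. All its columns are $\le_\gamma w$ and all its rows
are $\le_\delta x$ if and only if it is valid and its first two letters, as far as
they exist, are $\w{Ba}$. The same holds, with $\w{aB}$, for a path starting with
$w,x$.
\end{lema}
\duk
Suppose that the word is as stated. The pivot of $w$ and a later column is the
first row after $w$ or follows $\w b$. So it has the letter $\w a$, and the later
column is $<_\gamma w$. The pivot of $x$ and a later row is $w$ or follows $\w A$. So
it has the letter $\w B$, and the later row is $<_\delta x$.

Conversely, a first letter $\w b$ produces a row above $x$, and a second letter
$\w A$ a column above $w$. If the first forbidden factor is $\w{bA}$, its row is a
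$\w{baB}\dots$-record by Lemma~\ref{records}, and so the next column is
$>_\gamma w$. If it is $\w{Ab}$, its column is an $\w{ABa}\dots$-record, and so the
next row is $>_\delta x$. The last statement follows by symmetry.
\kduk

A {\em fork\/} is a path divided by an interior row $x$ into a {\em main arm\/}
and a {\em side arm\/}, such that $x$ has the letter $\w a$ when we walk from the
main arm to the side arm. Each arm is read from $x$ outwards, and we require
both words to begin with $\w B$. An arm {\em wins\/} in an order if its end is the
larger of the two ends. The definition of $<_{cs}$ gives at once the following
{\em peeling principle\/}.
\begin{quote}
If the next-to-last vertices of the two arms are $s$-records of their arms and
both have the letter $c$, then the ends are $cs$-records, and they compare in
$<_{cs}$ as the next-to-last vertices compare in $<_s$.
\end{quote}

\begin{lema}\label{fork}
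Let $\eta=\w b\dots$. Let both arms of a fork be valid and end with the letter
$\w B$. Let $z$ be the $<_\eta$-largest row other than the two ends. If $z=x$, the
side arm wins in $<_{\w{Ba}\eta}$. Otherwise the arm containing $z$ wins.
\end{lema}
\duk
If $z\ne x$ then $z$ follows $\w b$ and has the letter $\w a$. In both cases $z$
has the letter $\w a$ when we walk towards the end of the alleged winner. So the
$<_{\w a\eta}$-largest column lies on that arm. It is either the last column of
the arm or is followed by a row with the letter $\w A$. Hence it has the letter
$\w B$, and it is the pivot of the two ends.
\kduk

A word, or a walk, is {\em full\/} if it is valid, begins with $\w B$, and has an
$\w A$ before its first $\w b$ and between any two letters $\w b$. We fix the word
$$
\theta=\w{babaB\,aB\,aB}\cdots.
$$

\begin{lema}\label{full}
Let a valid path from a row $x$ to another row begin with the letter $\w B$. It is
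full if and only if $x$ is its $<_\theta$-largest row.
\end{lema}
\duk
Write $\theta=\w b\theta'$, so that $\theta'=\w a\,\w{baB}\dots$. We claim that a
column $y$ is a $\theta'$-record exactly if no $\w A$ occurs between the last
$\w b$ before $y$ (or $x$, if there is none) and $y$. For the first column this is
trivial. Otherwise consider the rows in this stretch. In the order
$\w{baB}\dots$ they decrease, and by Lemma~\ref{records} the first of them exceeds
all rows between $x$ and itself. So the pivot of $y$ and any earlier column lies
in the stretch. If all these rows have the letter $\w a$, then $y$ is a record. If
one of them has $\w A$, the column just before it exceeds $y$. This proves the
claim.

Thus the path is full exactly if all its $\theta'$-records have the letter $\w B$.
These records are precisely the pivots of $x$ and the later rows.
\kduk

For $U\subset\N$ we define
$$
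\varepsilon_U=C_1C_2C_3\cdots,\qquad
C_i=\begin{cases}\w{baBABa}&\mbox{if }i\in U,\\
\w{baBa}&\mbox{if }i\notin U.\end{cases}
$$
The order given by this word counts the letters $\w b$ on two arms, and in the
case of a tie it reveals whether the count belongs to $U$.

\begin{lema}\label{count}
Let both arms of a fork end with the letter $\w b$. Let the main arm be full, and
let the word of the side arm be $\w{Bab}$, or $\w{Baba}$ followed by a full word.
Let $n$ and $n^*$ be the numbers of letters $\w b$ on the main and the side arm.
The main arm wins in $<_{\varepsilon_U}$ if and only if $n>n^*$ or $n=n^*\in U$.
\end{lema}
\duk
Write $\varepsilon_U=C_1\eta$; then $\eta=\w{baB}\dots$. We use induction on
$\min(n,n^*)$. Both arms end with $\w{Bab}$. By Lemma~\ref{records} and peeling,
their ends compare as their last columns $y,y^*$ do in the order obtained by
deleting the first letter of $\varepsilon_U$.

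Suppose that $1\notin U$. This order is then $<_{\w{aBa}\eta}$. Peeling once more,
we see that $y,y^*$ compare as the rows $r,r^*$ preceding them do in
$<_{\w{Ba}\eta}$.

Suppose that $1\in U$, so that the order is $<_{\w{aBABa}\eta}$. Let $z$ be the
$<_{\w{ABa}\eta}$-largest column strictly between $y$ and $y^*$. It is the first
column of its arm or follows $\w A$, so it has the letter $\w B$. Hence the
$<_{\w{BABa}\eta}$-largest row between $y$ and $y^*$ lies beyond $z$ on the same
arm. The column after this row has the letter $\w b$, so the row has $\w a$.
Therefore the arm containing $z$ wins.

If now $n^*=1$, the only candidate for $z$ on the side arm is its first column.
The path from there through $x$ along the main arm is valid, and the main arm
contains an $\w A$. By Lemma~\ref{records}, $z$ is on the main arm, and the main
arm wins, as claimed. If $n^*>1$, both arms contain an $\w A$, and on each arm the
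largest candidate is the column following the last $\w A$. Let $r,r^*$ be the
rows carrying these last letters $\w A$. They follow $\w B$, so by peeling the two
candidates compare as $r,r^*$ do in $<_{\w{Ba}\eta}$.

In all remaining cases, then, we have to compare in $<_{\w{Ba}\eta}$ two rows
$r,r^*$ that follow $\w B$. By fullness, each has exactly one letter $\w b$ after
it on its arm. Apply Lemma~\ref{fork} to the arms cut at $r$ and $r^*$. By
Lemma~\ref{records}, the $<_\eta$-largest row of a cut arm is the one following
its last $\w b$, or $x$ if it has no $\w b$. If $n=n^*=1$, which at this point
implies $1\notin U$, the side arm wins. If just one of $n,n^*$ equals $1$, the
other arm wins. If $n,n^*>1$, we are left with the same problem for $\eta$,
$n-1$ and $n^*-1$.
\kduk

\section{Undecidability}\label{undec}

We first construct the matrices that will avoid $\F_M$ when $M$ does not halt.
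Fix $U\subset\N$ and $d\in\N$, and put
$$
\gamma=\w A\,\varepsilon_U,\qquad\delta=\w{bABa}\,\theta.
$$
The construction consists of three lifts.

Apply Theorem~\ref{real} to $K_{d,d}$, with $\ell=2d+2$ and any rule whose row
order is $\w{Ba}\dots$, and call the result $K_0$. Rows adjacent to a letter $\w b$
on a valid walk have the letter $\w a$. So along a run of column letters $\w b$ the
columns increase in $K_{d,d}$, and such a run has at most $d$ terms. By
Lemma~\ref{records}, the rows following the letters $\w B$ of a valid walk
therefore increase in $K_0$. Thus all valid walks in $K_0$, and in its lifts, have
length at most $L=(2d+4)(v(K_0)+1)$.

Next apply Theorem~\ref{real} to $K_0$, with $\ell=2L+20$ and the rule
$(<_\gamma,<_\delta)$. We obtain a turn graph $K$ of girth greater than $\ell$, with
linear orders $<_\gamma$ on all its columns and $<_\delta$ on all its rows. They
agree with the orders of Section~\ref{lex} on every path of length at most $\ell$.
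All paths considered below are this short.

The last lift is a part of the homology cover of $K$. Let $E$ be the edge set of
$K$, with every edge directed from its row to its column. We view $z\in\Z^E$ as a
1-chain with boundary $\partial z$, and write $[W]$ for the chain of a walk $W$.
Take all pairs $(v,z)$ with $v\in K$ and $z\in\{0,1\}^E$. For every edge $e=xy$, with
row $x$, join $(x,z)$ to $(y,z+1_e)$ whenever $z_e=0$. The value $\partial z-v$ is
constant along edges. Let $H$ be the densest of the subgraphs obtained by fixing
this value. Each lift keeps at least half of the density, so
\begin{equation}\label{size}
e(H)\ge\frac d{16}\,v(H)\quad\mbox{and}\quad v(H)\le g(d),
\end{equation}
where $g$ is a primitive recursive function independent of $U$. We denote a
vertex of $H$ and its projection to $K$ by the same letter $v$, and its vector by
$z(v)$. Then $\partial(z(v')-z(v))=v'-v$. In particular, distinct vertices of $H$
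have distinct vectors.

We make $H$ a matrix. To order the rows, list $E$ by $<_\gamma$-decreasing columns,
and edges with a common column in decreasing local order. Put $v<v'$ if the first
nonzero coordinate of $z(v')-z(v)$ is negative. To order the columns, list $E$ in
the same way by $<_\delta$-decreasing rows, and put $v<v'$ if the first nonzero
coordinate is positive. The definitions give the following fact.
\begin{enumerate}
\item[$(*)$] Let $z(v')-z(v)=[W]+c$, where $W$ is a path from $v$ to $v'$ in $K$. Let
$v,v'$ be rows, and let some column of $W$ be $<_\gamma$-larger than the columns of
all edges in the support of $c$. Then $v,v'$ compare in $H$ as the ends of $W$ do
in $<_{\w b\gamma}$. The same holds for columns $v,v'$, with rows, $<_\delta$ and
$<_{\w a\delta}$ in place of columns, $<_\gamma$ and $<_{\w b\gamma}$.
\end{enumerate}
In particular, the orders of $H$ extend the local orders inherited from $K$.

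We now define some configurations of bounded size, which make sense in any
matrix. A {\em start\/} $\sigma$ consists of
\begin{itemize}
\item a row $x$ with neighbours $y^-<w<y^+$;
\item neighbours $x^-<x^+<x$ of $w$;
\item a walk $x,y^+,\dots,u(\sigma)$ with the word $\w{BAba}$.
\end{itemize}
An {\em end\/} $\tau$ consists of
\begin{itemize}
\item a walk $t_0,t_1,\dots,t_6,\dots,u(\tau)$ with the word $\w{ABabaBAba}$;
\item a walk $t_4,t_5,\dots,\rho(\tau)$ with the word $\w{Ab}$.
\end{itemize}
Here $t_1,t_3,t_5$ and $\rho(\tau)$ are rows, and $t_0,t_2,t_4,t_6,u(\sigma),u(\tau)$
are columns. We write $\Link(\sigma,\tau)$ for the condition
$$
x^-<t_1,t_3,t_5<x^+,\qquad y^-<t_0,t_2,t_4,t_6<y^+,\qquad u(\tau)<u(\sigma).
$$
It involves no edge between $\sigma$ and $\tau$. Nevertheless, in $H$ it certifies a
path.

Let $\sigma$ be a start and $\tau$ an end in $H$. A {\em route\/} from $\sigma$ to
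$\tau$ is a path $W$ in $K$ with the following properties.
\begin{enumerate}
\item[(R1)] $W$ is valid and its word begins with $\w{Ba}$. It starts with
$x,w,x_1$, where $x^-\le x_1\le x^+$ in the local order at $w$, and it ends with
$t_3,t_4,t_5$.
\item[(R2)] $z(t_5)-z(x)=[W]+c$, where every edge in the support of $c$ has its
column $<_\gamma w$ and its row $<_\delta x$.
\item[(R3)] $W$ is full.
\end{enumerate}
By the girth of $K$ there is at most one route.

\begin{lema}\label{link}
Let $\sigma$ be a start and $\tau$ an end in $H$.
\begin{enumerate}
\item If $\Link(\sigma,\tau)$ holds, there is a route from $\sigma$ to $\tau$.
\item If there is a route that ends with $t_0,\dots,t_5$ and has $x^-<x_1<x^+$, then
$\Link(\sigma,\tau)$ holds.
\end{enumerate}
\end{lema}
\duk
We first show that, given (R1) and (R2), property (R3) is equivalent to
$u(\tau)<u(\sigma)$. The path from $u(\tau)$ to $u(\sigma)$ formed by $W$ and the two
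attached walks is a fork at $x$. By $(*)$ its ends compare in the order
$\w a\delta=\w{abA}\,\w{Ba}\theta$. Both arms end with $\w{BAba}$. The rows carrying
the final letters $\w A$ are $\w{Ba}\theta$-records by Lemma~\ref{records}. Peeling
three times, we see that the ends compare as these rows do in $<_{\w{Ba}\theta}$. The
rows strictly between them are exactly the rows of $W$. By Lemmas~\ref{fork}
and~\ref{full}, the side arm wins if and only if $W$ is full.

1. Let $\Gamma$ be the subgraph of $K$ induced by the columns $\le_\gamma w$ and the rows
$\le_\delta x$. The vectors $z(x^-)$ and $z(x^+)$ agree with $z(x)$ on all edges whose
column is $>_\gamma w$. These edges form an initial segment of the first list. So the
vectors of $t_1,t_3,t_5$, which lie between $x^-$ and $x^+$, agree with $z(x)$ there as
well. Similarly, the vectors of $t_0,t_2,t_4,t_6$ agree with $z(x)$ on all edges whose
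row is $>_\delta x$. The vectors of two neighbours of a vertex differ on two edges at
that vertex. It follows that $t_1,\dots,t_5\in\Gamma$, and then that $z(t_5)-z(x)$ is
supported in $\Gamma$.

By Lemma~\ref{quadrant}, a walk in $\Gamma$ of length at most $L+1$ that starts with the
edge $xw$, in either direction, is valid. So no such walk has length $L+1$, and the
component of $\Gamma$ containing $xw$ is a tree. The chain $z(t_5)-z(x)$ has boundary
$t_5-x$. Hence $t_5$ lies in this tree, and the chain equals $[W]+c$, where $W$ is the
path in the tree from $x$ to $t_5$ and $c$ is supported in other components of
$\Gamma$. This gives (R2).

On the edges at $w$, the vector $z(t_3)-z(w)$ equals $-1_e$, where $e$ is the first edge
of the path in the tree from $w$ to $t_3$. Since $x^-<t_3<x^+$, this edge leads to a row
$x_1$ with $x^-\le x_1\le x^+$. So the path from $x$ to $t_3$ starts with $x,w,x_1$. Root
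the tree at $x$. If $t_4$ were the parent of $t_3$, the path from $x$ to $t_1$ would end
with $t_4,t_3,t_2,t_1$ and contain $\w{Ab}$, contrary to Lemma~\ref{quadrant}. Thus $W$
ends with $t_3,t_4,t_5$, and Lemma~\ref{quadrant} gives the rest of (R1). We have seen
that (R3) follows.

2. The paths from $x^-$ and $x^+$ to $t_1,t_3,t_5$ pass through $w$, which is their
$<_\gamma$-largest column by Lemma~\ref{quadrant}. The paths from $y^-$ and $y^+$ to
$t_0,t_2,t_4,t_6$ pass through $x$, which is their $<_\delta$-largest row. So $(*)$ gives
the first two conditions of $\Link(\sigma,\tau)$, and the third follows from (R3).
\kduk

Next we translate a machine into statements about distances. A {\em two-counter
machine\/} has counters $0$ and $1$, an initial state $q_0$ and a halting state $q_h$.
Every state $q\ne q_h$ either {\em increases\/} a counter $s$ and passes to a state $q'$,
or {\em tests\/} it. In a test, if counter $s$ is positive the machine decreases it and
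passes to $q'$, and otherwise it passes to $q''$. It is undecidable whether such a
machine halts when started with both counters zero (Minsky \cite{mins}).

We introduce unknown sets $P_0,P_1,Z_0,Z_1\subset\N$, and $S_q\subset\N$ for every state
$q$. They have to satisfy the {\em facts\/}
$$
1\in P_0,\quad1\in Z_0,\quad2\in P_1,\quad2\in Z_1,\quad3\in S_{q_0}.
$$
For integers $m_0<m_1<\cdots$ we write $R[i,j]$ for $m_j-m_i\in R$. For $s=0,1$ let $Q_s$
be the conjunction of
$$
P_s[0,1],\ P_s[1,2],\ P_s[2,3],\ P_s[3,4],\ P_{1-s}[0,2],\ P_{1-s}[1,3],\ P_{1-s}[2,4].
$$
The sets also have to satisfy, for all $m_0<m_1<\cdots$, the {\em clauses\/}
$$
\begin{array}{rcll}
Q_s&\Rightarrow&P_s[0,4]&(s=0,1),\\
Q_s,\ P_{1-s}[4,5],\ S_q[3,5]&\Rightarrow&S_{q'}[0,5]&(q\mbox{ increases }s),\\
Q_s,\ P_{1-s}[4,5],\ S_q[0,5]&\Rightarrow&S_{q'}[3,5]&(q\mbox{ tests }s),\\
Z_s[3,4],\ P_{1-s}[4,5],\ S_q[3,5]&\Rightarrow&S_{q''}[3,5]&(q\mbox{ tests }s),\\
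S_{q_h}[0,1]&\Rightarrow&\mbox{false}.
\end{array}
$$

\begin{lema}\label{arith}
Such sets exist if and only if the machine does not halt.
\end{lema}
\duk
Consider the sets $P_s=\{2^s4^i:i\ge0\}$, $Z_s=\{2^s\}$ and
$$
S_q=\{4^i+2\cdot4^j:\mbox{ the machine reaches state $q$ with counters $i,j$}\}.
$$
A sum of two powers of two is a power of two only if they are equal. So for these
sets $Q_s$ forces $m_0,\dots,m_4$ to be equally spaced. The number $4^i+2\cdot4^j$
determines $i$ and $j$. Hence the facts and the first four kinds of clauses hold, and
the last clause holds if the machine does not halt. Conversely, by induction any
solution includes these sets, and so $S_{q_h}\ne\emptyset$ if the machine halts.
\kduk

\begin{veta}\label{main}
From a two-counter machine $M$ one can compute a finite family $\F_M$ of acyclic
matrices with the following properties.
\begin{enumerate}
\item If $M$ halts, then $\ex(\F_M,n)\ll n$.
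\item If $M$ does not halt, then $\ex(\F_M,n)\not\ll n\cdot f(\alpha(n))$ for every
primitive recursive function $f$.
\end{enumerate}
In particular, it is undecidable whether a finite family of matrices has a linear
extremal function.
\end{veta}
\duk
Rename the unknown sets $R_1,\dots,R_r$ and put $\kappa=2r+3$. To define $\F_M$ we need a
few more configurations.

An end $\tau$ {\em succeeds\/} a start $\sigma$ if there is a walk $x,w,x_1,\dots$ with the
word $\w{BaBABab}$ that ends with $t_0,\dots,t_5$ and has $x^-<x_1<x^+$. An end $\tau'$
{\em succeeds\/} an end $\tau$ if there is a walk $t_4,t_5,\dots$ with the word
$\w{aBaBABab}$ that ends with $t_0',\dots,t_5'$. A {\em station\/} consists of a start and
an end with $x=t_5$ and $w>t_4$. A {\em meter\/} for a start $\sigma$ and an end $\tau$
consists of
\begin{itemize}
\item a second start $\sigma^*$ and a second end $\tau^*$;
\item a walk $x,\dots,x^*,w^*$ with the word $\w{Baba}$ whose second vertex is larger
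than $w$;
\item ends $\tau_0=\tau,\tau_1,\dots,\tau_{\kappa+2}$ and
$\tau^*_0=\tau^*,\tau^*_1,\dots,\tau^*_{\kappa+2}$, each succeeding the previous one in its
sequence.
\end{itemize}
The {\em bit\/} $\beta_i$ of the meter is $1$ if $\rho(\tau_i)>\rho(\tau_i^*)$, and $0$
otherwise. The meter is {\em marked\/} if $\Link(\sigma,\tau)$ and $\Link(\sigma^*,\tau^*)$
hold and $\beta_0\beta_1\beta_2=110$. We impose the following axioms on a matrix.
\begin{enumerate}
\item[(A1)] If $\tau$ succeeds $\sigma$, then $\Link(\sigma,\tau)$.
\item[(A2)] Suppose that $\Link(\sigma,\tau)$ holds, $\tau'$ succeeds $\tau$, and the start
$\sigma'$ differs from $\sigma$ only in having a smaller $x^-$ and a larger $x^+$. Then
$\Link(\sigma',\tau')$.
\item[(A3)] Let $1\le m\le3$. Suppose that in a meter $\tau$ is reached from $\sigma$ by
$\kappa m$ successions, and $\tau^*$ from $\sigma^*$ by $\kappa m-1$ successions. Then
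$\beta_0\beta_1\beta_2=110$, and $\beta_{2j+1}=1$ for every fact $m\in R_j$.
\item[(A4)] A marked meter has $\beta_\kappa\beta_{\kappa+1}\beta_{\kappa+2}=110$.
\item[(A5)] For each clause there is one axiom. Take a station $X_i$ for each $m_i$
occurring in the clause. For each premise or conclusion $R_j[i,i']$ take a marked meter
for the start of $X_i$ and the end of $X_{i'}$. If $\beta_{2j+1}=1$ in the meter of every
premise $R_j[i,i']$, then the corresponding bit of the conclusion is $1$. For the last
clause, the axiom says that this situation does not occur.
\end{enumerate}
Each axiom has finitely many variables, all incident with prescribed edges. It states
that whenever the prescribed edges are present, a certain Boolean combination of
comparisons is true. Hence a violation in a matrix persists in every matrix
containing it. Let $k$ be the largest number of variables in an axiom. We define $\F_M$
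as the set of acyclic matrices with at most $k$ vertices, none of them isolated, that
violate an axiom. A matrix satisfying the axioms is $\F_M$-free, and an acyclic
$\F_M$-free matrix satisfies the axioms.

\smallskip
1. Suppose that $\ex(\F_M,n)\not\ll n$. Theorem~\ref{ramsey} gives a proper rule avoiding
$\F_M$. Use it to order the infinite turn tree in which every local order is that of the
rationals. The axioms hold in this tree, since a violation would lie in a finite
subtree.

Take any two-way infinite path whose word is periodic with period $\w{aBaBABab}$, or a
ray of such a path, and call the rows following $\w b$ its {\em posts\/}. At a post we can
build an end whose walk $t_0\dots t_5$ runs along the path. We can also build a start
whose $w$ is the next vertex of the path and whose $x^-,x^+$ lie strictly on either side
of the vertex after that. Then $\Link(\sigma,\tau)$ holds for every such start and every
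such end at a later post. This follows from (A1) and (A2) by induction on the number of
posts passed, because we may always first shrink the interval between $x^-$ and $x^+$.

Fix one two-way infinite path of this kind. A {\em standard meter of length\/} $m$ has
$\sigma$ and $\tau$ on it, $\kappa m$ posts apart. It has $\sigma^*$ and $\tau^*$ on a ray
of the same kind, $\kappa m-1$ posts apart, and the further ends at the subsequent posts.
Standard meters exist for all such $\sigma$ and $\tau$, and both of their $\Link$
conditions hold. By (A3), (A4) and induction on $m$, they are all marked. Let $R_j$ be
the set of those $m$ for which every standard meter of length $m$ has $\beta_{2j+1}=1$. By
(A3) these sets satisfy the facts. By (A5), applied to stations at the posts numbered
$\kappa m_0,\kappa m_1,\dots$, they satisfy the clauses. By Lemma~\ref{arith}, $M$ does not
halt.

\smallskip
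2. Suppose that $M$ does not halt. Take sets $R_j$ from Lemma~\ref{arith} and put
$$
U=\{\kappa m,\ \kappa m+1:\ m\in\N\}\cup\{\kappa m+2j+1:\ 1\le j\le r,\ m\in R_j\}.
$$
We show that for every $d$ the matrix $H$ built from $U$ satisfies the axioms.

If $\tau$ succeeds $\sigma$, the connecting walk is a route with one letter $\w b$. If
$\tau'$ succeeds $\tau$, a route to $\tau$ extends to a route to $\tau'$ with one more
letter $\w b$. So (A1) and (A2) follow from Lemma~\ref{link}.

Consider a meter for which there are routes from $\sigma$ to $\tau$ and from $\sigma^*$ to
$\tau^*$, with $n$ and $n^*-1$ letters $\w b$, respectively. The path from $\rho(\tau_i)$ to
$\rho(\tau^*_i)$ is a fork at $x$ that contains both $w$ and $w^*$. So by $(*)$ its ends
compare in the order $\w b\gamma=\w{bA}\,\varepsilon_U$. Both arms end with $\w{bAb}$. By
Lemma~\ref{records} we can peel off the last two letters, and Lemma~\ref{count} gives
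\begin{equation}\label{bits}
\beta_i=1\iff n>n^*,\ \mbox{ or }\ n=n^*\mbox{ and }n+i\in U.
\end{equation}
This proves (A3). A marked meter has both routes by Lemma~\ref{link}. Its bits are not
all equal, so $n=n^*$. Two consecutive numbers $n,n+1$ lie in $U$ only if $\kappa$ divides
$n$. Thus $n=\kappa m$ for some $m$. Now (\ref{bits}) gives (A4), and it shows that
$\beta_{2j+1}=1$ exactly if $m\in R_j$.

In each clause, every two consecutive indices occur together in a premise. So in (A5)
every station is joined to the next one by a route. These routes concatenate to valid
walks, since they meet in the factor $\w{baB}$. By the girth of $K$, the route between
any two of the stations is such a concatenation. Hence the numbers $m$ of the meters
are the differences $m_{i'}-m_i$ of one increasing sequence, and (A5) follows from the
clause.

So $H$ is $\F_M$-free. Suppose that $\ex(\F_M,n)\le Cn\cdot f(\alpha(n))$ for all $n$, with an
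integer $C$ and a primitive recursive $f$, which we may take positive and
nondecreasing. Put $d=16Cf(m)+1$. For large $m$ the Ackermann function at $m$ exceeds
$g(d)$, so $\alpha(v(H))\le m$. Then $H$ has density at most $Cf(m)<d/16$, contrary to
(\ref{size}).
\kduk

We pass to the setting of \cite{klaz}. A hypergraph on a linearly ordered vertex set
contains $F$ if there are an increasing injection of the vertices of $F$ and an
injection of its edges that preserve incidences. For a family $\F$, the functions
$\gex(\F,n)$ and $\ex_e(\F,n)$ are the maximum numbers of edges in an $\F$-free simple
graph and simple hypergraph, respectively, with at most $n$ vertices.

\begin{dusl}\label{hyper}
For finite families $\F$ of ordered forests, each of the statements $\gex(\F,n)\ll n$ and
$\ex_e(\F,n)\ll n$ is undecidable. The same is true with the bound $n\cdot f(\alpha(n))$,
for some primitive recursive $f$, in place of $n$.
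\end{dusl}
\duk
View the members of $\F_M$ as ordered graphs with the rows before the columns, and let
$\F$ consist of these together with $(\{1,2\},\{2,3\})$ and $(\{1,2\},\{3,4\})$. A graph
avoids the last two exactly if all left endpoints precede all right endpoints. Hence
$\gex(\F,n)=\ex(\F_M,n)$.

For hypergraphs we use a standard device from the theory of Berge hypergraphs; compare
\cite{gepa}. Go through the edges of an $\F$-free simple hypergraph, and choose in each
edge, if possible, a pair of vertices not chosen before. The chosen pairs form an
$\F$-free graph $G$, which is bipartite. An edge in which nothing was chosen is a clique
of $G$, so it is a singleton or an edge of $G$. Therefore
$$
\gex(\F,n)\le\ex_e(\F,n)\le n+2\,\gex(\F,n),
$$
and Theorem~\ref{main} applies.
\kduk

\section{Concluding remarks}

Theorem~\ref{main} also restricts the possible linear bounds. There is no computable
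function $c$ such that $\ex(\F,n)\le c(\F)\cdot n$ for every linear finite family $\F$.
Otherwise a matrix violating this bound would certify nonlinearity, and we could
enumerate the machines that do not halt.

The families $\F_M$ are large, and their size grows with $M$. Theorem~\ref{main} shows
that an effective characterization of the linear matrices cannot extend to
simultaneous avoidance, but it does not exclude one for a single matrix.

\begin{prob}
Is it decidable whether one given matrix has a linear extremal function? Is there a
number $t$ such that linearity is undecidable for families of $t$ matrices?
\end{prob}

Every member of $\F_M$ can be taken to have a bounded number of components, independent
of $M$, because each axiom involves a bounded number of connected configurations. With
one component the problem is decidable by Theorem~\ref{conn}.

\begin{prob}
Is linearity decidable for finite families of matrices with at most two components?
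\end{prob}

\begin{thebibliography}{99}

\bibitem{bien} {\sc D. Bienstock and E. Gy\H ori}, An extremal problem on sparse 0-1
matrices, {\it SIAM J. Discrete Math.}, {\bf 4} (1991), 17--27.

\bibitem{disu} {\sc W. Dicks and Z. \v Suni\'c}, Orders on trees and free products of
left-ordered groups, arXiv:1405.1676.

\bibitem{ehr} {\sc P. Erd\H os, A. Hajnal and R. Rado}, Partition relations for cardinal
numbers, {\it Acta Math. Acad. Sci. Hungar.}, {\bf 16} (1965), 93--196.

\bibitem{fure} {\sc Z. F\"uredi}, The maximum number of unit distances in a convex
$n$-gon, {\it J. Combin. Theory Ser. A}, {\bf 55} (1990), 316--320.

\bibitem{fuha} {\sc Z. F\"uredi and P. Hajnal}, Davenport--Schinzel theory of matrices,
{\it Discrete Math.}, {\bf 103} (1992), 233--251.

\bibitem{fkmv} {\sc Z. F\"uredi, A. Kostochka, D. Mubayi and J. Verstra\"ete}, Ordered and
convex geometric trees with linear extremal function, arXiv:1812.05750.

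\bibitem{gene} {\sc J. Geneson}, Extremal functions of forbidden double permutation
matrices, {\it J. Combin. Theory Ser. A}, {\bf 116} (2009), 1235--1244.

\bibitem{gepe} {\sc J. Geneson and S. Pettie}, Classification of forbidden 0-1 patterns by
their extremal function, arXiv:2611.23333.

\bibitem{gepa} {\sc D. Gerbner and C. Palmer}, Extremal results for Berge hypergraphs,
{\it SIAM J. Discrete Math.}, {\bf 31} (2017), 2314--2327.

\bibitem{gili} {\sc L. Gishboliner and X. Li}, Extremal numbers of acyclic matrices,
arXiv:2609.20726.

\bibitem{kesz} {\sc B. Keszegh}, On linear forbidden submatrices, {\it J. Combin. Theory
Ser. A}, {\bf 116} (2009), 232--241.

\bibitem{klaz} {\sc M. Klazar}, Extremal problems for ordered (hyper)graphs: applications
of Davenport--Schinzel sequences, arXiv:math/0305037.

\bibitem{kuta} {\sc G. Kucheriya and G. Tardos}, On edge-ordered graphs with linear
extremal functions, arXiv:2309.10558.

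\bibitem{mata} {\sc A. Marcus and G. Tardos}, Excluded permutation matrices and the
Stanley--Wilf conjecture, {\it J. Combin. Theory Ser. A}, {\bf 107} (2004), 153--160.

\bibitem{mins} {\sc M. Minsky}, {\it Computation: Finite and Infinite Machines},
Prentice-Hall, 1967.

\bibitem{peta} {\sc S. Pettie and G. Tardos}, A refutation of the Pach--Tardos conjecture
for 0-1 matrices, {\it Combinatorica}, {\bf 45} (2025), article 59.

\bibitem{tard05} {\sc G. Tardos}, On 0-1 matrices and small excluded submatrices,
{\it J. Combin. Theory Ser. A}, {\bf 111} (2005), 266--288.

\bibitem{tard13} {\sc G. Tardos}, Construction of locally plane graphs with many edges.
In: J. Pach (ed.), {\it Thirty Essays on Geometric Graph Theory}, Springer, 2013;
pp. 541--562.

\end{thebibliography}

\end{document}
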